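# The complexity of piecewise isometries and polyhedral billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buzzi proved that the number $p(n)$ of itineraries of length $n$ of a piecewise isometry grows subexponentially. We show that it need not grow polynomially, and we determine how fast it can grow for algebraic data. In dimension $d$, the supremum of the exponents $\alpha$ for which growth $\exp(n^\alpha)$ occurs is $1-\Theta(1/d)$. We prove upper and lower bounds of the same kind for billiards in convex polytopes. In contrast, every planar polygon has at most $n^{O(\log n/\log\log n)}$ generalized diagonals of length at most $n$.

## 1. Introduction

A *piecewise isometry* $T$ of a convex polytope $X\subset\mathbb R^d$ consists of finitely many disjoint open convex polytopes $X_i$ whose closures cover $X$, together with isometric maps $T:X_i\to X$. It is *invertible* if the images are disjoint. Its *complexity* $p(n)$ is the number of words $i_0\dots i_{n-1}$ for which some point $x$ satisfies $T^tx\in X_{i_t}$ for all $t<n$.

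For the billiard in a convex polytope, $p(n)$ is the number of sequences of $n$ facets hit consecutively by a nonsingular orbit. The *data* of either system are the coefficients of its defining inequalities and isometries.

### Previous results

Symbolic growth of piecewise isometries was studied by Goetz [7]. The bound $\log p(n)=o(n)$ was proved by Gutkin and Haydn [10] for polygon exchanges, and by Buzzi [5] for all piecewise isometries. For billiards it is due to Katok [13] for polygons and to Bédaride [2] for convex polyhedra in $\mathbb R^3$.

Polynomial bounds are known for special classes, including rational polygons [6, 15], polygonal outer billiards [11] and cubes [3]. They are conjectured for all polygons [9]. The measure-theoretic complexity of polyhedral billiards is also polynomially bounded [14].

This leaves two questions about piecewise isometries and higher-dimensional billiards. Is the complexity always polynomial? If not, how fast can it grow? To my knowledge, no superpolynomial example was known, and no rate was known in the theorems of Buzzi and Bédaride, even for rational data.

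### New results

**Theorem 1.** Put $r=d+1$ for a piecewise isometry in $\mathbb R^d$, and $r=d(d+1)/2$ for a billiard in a convex polytope in $\mathbb R^d$.

1. If the data are algebraic, then $\log p(n)=O(n^{1-1/r})$.
2. If the data are rational functions over $\mathbb Q$ of real parameters, then $\log p(n)=O(n^{1-1/(2^r-1)})$ for almost every parameter. In particular, this holds for almost every convex polytope.

**Theorem 2.** There is an absolute constant $K$ such that, for every $d>K$, there exist

1. an invertible piecewise isometry of a box in $\mathbb R^d$, with rational data, and
2. a billiard in a convex polytope in $\mathbb R^d$, with algebraic data,

each satisfying $\log p(n)\ge c\,n^{1-K/d}$ for some $c>0$ and all large $n$.

Thus polynomial growth fails in both classes. Moreover, if $\alpha_d$ is the supremum of $\limsup_n \log\log p(n)/\log n$ over piecewise isometries in $\mathbb R^d$ with algebraic data, then
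$$1-\frac Kd\le\alpha_d\le1-\frac1{d+1}.$$

Planar billiards behave differently.

**Theorem 3.** On every closed flat surface with cone points, the number of saddle connections of length at most $L$ is $L^{O(\log L/\log\log L)}$. The same bound holds for the generalized diagonals of every polygon.

The previous bounds for irrational polygons were $e^{o(L)}$ in general [13] and $O(e^{L^\varepsilon})$ for almost every triangle [19]. For topologically generic polygons, growth $L^{2+o(1)}$ was known along a subsequence [14].

I do not prove a rate for arbitrary transcendental data in Theorem 1. Polynomial growth in low dimensions, including Katok's conjecture for polygons, remains open.

### Method

The starting point is Scheglov's argument for triangles [19]. If a thin beam is cut twice within a short time, the two cuts form a short singular orbit. Short orbits are arithmetically separated, and a count at short times can be bootstrapped to long times.

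Section 2 applies this principle to several cutting hyperplanes at once, using an induction on dimension as in [5]. Section 3 builds a system for which each step of that bootstrap is nearly sharp. Section 4 realizes the system geometrically. Section 5 returns to Scheglov's connecting diagonals and removes the arithmetic hypothesis for surfaces.

Constants $C$ may change from line to line. They depend on the system unless called absolute.

## 2. The upper bound

Fix a finite set $\mathcal A\subset GL_r(\mathbb R)$ containing the identity, and a finite set $\mathcal L$ of row vectors containing $0$.

A *strategy* acts on an input $x\in\mathbb R^r$ in steps. At each step it chooses $\ell\in\mathcal L$ and $A\in\mathcal A$, depending only on the signs recorded so far. It records $\operatorname{sign}\ell x\in\{-,0,+\}$ and replaces $x$ by $Ax$. Each query is thus a linear form in the original input.

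Let $\mathcal F_m=\{\ell A_1\cdots A_k:\ell\in\mathcal L,\ A_i\in\mathcal A,\ k\le m\}$. For $a\ge1$, consider two hypotheses.

- **(G)** Products of $k$ elements of $\mathcal A$, and their inverses, have norm at most $(k+1)^C$.
- **(D$_a$)** Every nonzero minor of a matrix with rows in $\mathcal F_m$ has absolute value at least $\exp(-Cm^a)$.

**Proposition 4.** Under (G) and (D$_a$), every strategy has at most $\exp(Cn^{1-\beta_r})$ records of length $n$, where $1/\beta_j=1+a+\dots+a^{j-1}$.

*Proof.* Consider a strategy and a set of inputs such that all forms queried on these inputs in the first $n$ steps lie in one $j$-dimensional space $V$. Let $N_j(n)$ be the largest possible number of their records. This is nondecreasing in $n$, and $N_1(n)\le3$. We claim that
$$N_j(n)\le n^Ce^{Cm^a}N_{j-1}(m)^{\lceil n/m\rceil}\qquad(1\le m\le n,\ n\ge2).\tag{1}$$

Identify rows with vectors. Projecting an input orthogonally to $V$, or multiplying it by a positive number, does not change its record. Apart from the record of $0$, we may therefore assume that the inputs are unit vectors of $V$. Divide them into at most $(C/\varepsilon)^j$ classes of diameter at most $\varepsilon$.

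Let $Y$ consist of the inputs in one class that have a given record up to time $t$. They have all been multiplied by the same matrix $P$. Consider the forms queried on $Y$ in the next $m$ steps, stopping at time $n$. Each has the form $f=gP$ with $g\in\mathcal F_m$, and $|f|\le n^C$.

Call $f$ *active* if its sign is not constant on $Y$. In that case $|f(y)|\le\varepsilon n^C$ for every $y\in Y$.

Suppose that $j$ active forms $f_i=g_iP$ are independent. They are a basis of $V$, and they are all small on a unit vector of $V$. Their matrix therefore has least singular value at most $\varepsilon n^C$. Using both hypotheses,
$$e^{-Cm^a}\le|g_1\wedge\dots\wedge g_j|\le\|P^{-1}\|^j\,|f_1\wedge\dots\wedge f_j|\le\varepsilon n^C.$$
This is impossible if $\varepsilon=n^{-C'}e^{-C'm^a}$ with $C'$ large. For this $\varepsilon$, the active forms span a space of dimension at most $j-1$.

The answer to an inactive query is already determined by $Y$. We may replace that query by the zero form and continue as if the known answer had been received. Hence the record has at most $N_{j-1}(m)$ continuations over these $m$ steps. Applying this at $t=0,m,2m,\dots$ proves (1).

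If $\log N_{j-1}(m)\le Cm^{1-\beta}$, take $m=\lceil n^{1/(a+\beta)}\rceil$ in (1). This gives $\log N_j(n)\le Cn^{1-\beta/(a+\beta)}$. Induction from $\beta_1=1$ finishes the proof. ∎

*Proof of Theorem 1.* In homogeneous coordinates, Euclidean isometries act linearly on $\mathbb R^{d+1}$. Any finite set of them satisfies (G). One iterate of a piecewise isometry takes boundedly many steps of a strategy: query all defining inequalities, then apply the appropriate isometry.

For a billiard in $\{h_i\ge0\}$, represent the line through $x$ with direction $v$ by $X\wedge Y\in\Lambda^2\mathbb R^{d+1}$, where $X=(x,1)$ and $Y=(v,0)$. The next facet minimizes $h_i(X)/(-h_i(Y))$ among the indices with $h_i(Y)<0$. It is therefore determined by the signs of
$$h_i(Y)=(h_0\wedge h_i)(X\wedge Y)\quad\text{and}\quad(h_i\wedge h_j)(X\wedge Y),$$
where $h_0$ is the last coordinate. Reflections act through their exterior squares, which satisfy (G).

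It remains to check (D$_1$) in case 1 and (D$_2$) in case 2.

In case 1, multiplying a minor by an integer of size $e^{O(m)}$ gives an algebraic integer in a fixed number field. Its conjugates have size at most $e^{O(m)}$. If it is nonzero, its norm has absolute value at least $1$. This gives (D$_1$).

In case 2 we argue as in [12, 19]. There are $e^{O(m)}$ minors. Each equals $Q(\xi)/\Delta(\xi)^{r(m+1)}$, where $\xi\in\mathbb R^k$ is the parameter, $\Delta$ is fixed, and $Q$ is an integer polynomial of degree at most $D=Cm$.

Suppose $Q\ne0$. Then $|Q|\ge1$ somewhere on the complex unit torus. Bernstein's growth inequality, applied in each variable, gives $\sup_B|Q|\ge3^{-kD}$ on any cube $B\supset[-1,1]^k$. The Brudnyi–Ganzburg inequality [4] states that, for measurable $E\subset B$,
$$\sup_B|Q|\le(4k|B|/|E|)^D\sup_E|Q|.$$
So $\{\xi\in B:|Q(\xi)|\le e^{-Rm^2}\}$ has measure $O(e^{-Rm/C})$. For large $R$, these measures are summable over all minors and all $m$. The Borel–Cantelli lemma gives (D$_2$) almost everywhere. ∎

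## 3. A reversible system with many itineraries

### 3.1. Short products with very small entries

Let $m$ be a power of two, and write $M=64m=2^\kappa$. Put $\zeta=e^{i\varphi}=(4+3i)/5$, with $0<\varphi<\pi/2$. This is not an algebraic integer, so it is not a root of unity. By the theory of linear forms in logarithms [1, Theorem 3.1], $|\zeta^k-1|\ge(2k)^{-C}$ for all $k\ge1$, with $C$ absolute.

Dirichlet's theorem gives $1\le k\le26m$ such that $k\varphi$ is within $1/(4m)$ of $2\pi\mathbb Z$. Taking a suitable multiple of $k$, we obtain a positive integer $q\le(2m)^C$, with $C$ absolute, such that
$$q\varphi\equiv\theta\pmod{2\pi},\qquad \frac1{4m}\le\theta\le\frac1{2m}.$$
For $0\le i\le m$, let $z_i=\cos(\varphi+i\theta)$. Since $\cos(\varphi+\frac12)>e^{-1}$ and $\tan\varphi=\frac34$, we have $z_i\ge e^{-1}$ and $z_i/z_{i-1}\le e^{-12/M}$.

Put $a_{\ell,i}=z_i^{M^\ell}$ and $\eta_\ell=e^{-M^\ell}$. For $\ell,i\ge1$,
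$$\eta_\ell\le a_{\ell,i}\le\eta_{\ell-1}^{12}\,a_{\ell,i-1}.\tag{2}$$

In $SO(3)$, let $\rho$ be rotation by $\varphi$ about the first axis, and let $R$ be a quarter turn about the third. Both are rational. Set $S(g)=gRg^{-1}$. This is a quarter turn about $u=ge_3$, so it sends $e_3$ to $\langle e_3,u\rangle u+u\times e_3$. Consequently
$$S(g)_{33}=(g_{33})^2.$$
(Grover's fixed-point search [8] uses a similar recursion.) Define
$$g_{0,i}=\rho^{1+iq},\qquad g_{\ell,i}=S^\kappa(g_{\ell-1,i}).$$
Then $(g_{\ell,i})_{33}=a_{\ell,i}$.

### 3.2. Storing many signs in one vector

Consider the nested spaces $H_\ell=\mathbb R\oplus(\mathbb R^3)^\ell$. Let $b_0$ be the unit vector of the first summand. For $\ell\ge1$, let $b_\ell$ be the third basis vector of the $\ell$-th copy of $\mathbb R^3$, and let $g_{\ell,i}$ act on that copy.

Let $\gamma_{\ell,i}$ be the reflection exchanging $b_{\ell-1}$ and $g_{\ell,i}b_\ell$. It is a coordinate transposition conjugated by $g_{\ell,i}$, and
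$$\gamma_{\ell,i}b_\ell=b_\ell+a_{\ell,i}(b_{\ell-1}-g_{\ell,i}b_\ell).\tag{3}$$

Define procedures $E_\ell$, acting on $H_\ell$ and fixing its orthogonal complement.

- $E_0$ multiplies the $b_0$-coordinate by a freely chosen sign.
- $E_\ell$ does the following for $i=m,m-1,\dots,1$: apply $\gamma_{\ell,i}$, then run $E_{\ell-1}$.

Thus $E_\ell$ uses $m^\ell$ independent signs.

**Lemma 5.** Suppose that $x\in H_\ell$, $A>0$ and $|x-Ab_\ell|\le A\eta_\ell^2$. Run $E_\ell$ on $x$ with any signs. Then the $b_0$-coordinate is positive just before every execution of $E_0$.

*Proof.* This is clear for $\ell=0$. Let $\ell\ge1$. The procedure $E_{\ell-1}$ is orthogonal and fixes $b_\ell$, so it preserves distance to $Ab_\ell$. By (3), $\gamma_{\ell,j}$ increases that distance by at most $\sqrt2Aa_{\ell,j}$. By (2), the distance just before $\gamma_{\ell,i}$ is at most
$$A\Big(\eta_\ell^2+\sqrt2\sum_{j>i}a_{\ell,j}\Big)\le Aa_{\ell,i}(\eta_\ell+2\eta_{\ell-1}^{12})\le Aa_{\ell,i}\eta_{\ell-1}^2.$$
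The $H_{\ell-1}$-component of $A\gamma_{\ell,i}b_\ell$ is exactly $Aa_{\ell,i}b_{\ell-1}$. After $\gamma_{\ell,i}$, the $H_{\ell-1}$-component of the current vector therefore satisfies the induction hypothesis, with $Aa_{\ell,i}$ in place of $A$. ∎

### 3.3. One finite machine for all $m$

We use counters [16] and reversible flowcharts [20]. A *flowchart* in dimension $d$ is a finite directed graph whose edges, called *wires*, carry a vector of $\mathbb R^d$. Wires may have loose ends. There are three kinds of node.

- A *gate* has one incoming and one outgoing wire. It applies a fixed rational orthogonal matrix.
- A *split* has one incoming wire and two outgoing wires, labelled $+$ and $-$. It routes the vector according to the sign of a fixed rational linear form, which must not vanish on it.
- A *merge* is a reversed split. The vector may pass only if the sign of the form agrees with the label of its incoming wire.

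Passing one node is an injective partial map on pairs (wire, vector). Reversing all arrows and inverting all gates gives a flowchart that performs every run backwards.

**Proposition 6.** There is an absolute constant $B$ with the following property. For each $L\ge1$, there is a flowchart in dimension $16L+9$, with at most $B2^L$ nodes and with designated entry and exit wires. For every power of two $m$, it has $2^{m^L}$ runs from entry to exit that follow distinct paths, each of length at most $C_Lm^{L+B}$.

*Proof.* The vector consists of two registers $x,y\in H_L$, some counters, and a coordinate $\tau$ that never changes. The numbers $m,\kappa,q$ enter only as initial counter values.

**Counters.** A counter with value $c\ge0$ is a coordinate plane holding $w=\zeta^c$. Incrementing, decrementing and swapping counters are gates. For fixed $m$, only finitely many counter values will occur. Choose $\tau<1$ so close to $1$ that $\operatorname{Re}w-\tau$ is positive for $c=0$ and negative for all the other values. We can then split and merge on the condition $c=0$.

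**Loops.** Take counters $(c,c')=(k,0)$. Enter through the zero side of a merge on $c'$, and then test $c$. If $c=0$, swap the counters and exit. Otherwise increment $c'$, run a given body, decrement $c$, and return to the nonzero side of the merge.

If the body restores all counters, it runs $k$ times, and the loop also restores all counters. On pass $i$ the body sees $(c,c')=(k+1-i,i)$.

Two nested loops and one more gate give a flowchart $G_0$ that applies $\rho^{1+iq}$ to a chosen copy of $\mathbb R^3$, reading $i\le m$ from a given counter. It needs three further counters: one holding $q$ and two initially zero. Its running time is $O(m^{B_0})$ for an absolute $B_0\ge3$.

**A stack.** Take counters $(c,s)$ with $s=0$. The flowchart *pop* enters through the zero side of a merge on $s$. For $j=0,1,2$ in turn, it leaves by exit $j$ if $c=0$, and otherwise decrements $c$. If it has not left, it increments $s$ and returns to the merge. At each exit it swaps $c$ and $s$.

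Thus pop sends $(c,0)$ to $(\lfloor c/3\rfloor,0)$ through exit $c\bmod3$, in time $O(c+1)$. Its reverse, *push*, sends $(c,0)$ at entry $j$ to $(3c+j,0)$.

**Repeated squaring.** Suppose that $G$ applies $g$ in time $t$ and restores its counters. Take a new stack, initially zero, and a new counter $k$, initially $\kappa$.

Define two procedures $P_+$ and $P_-$. Each consists of a push, a body and a pop. The body of $P_\pm$ splits on $k=0$ and ends with a merge on $k=0$. Its branches are as follows.

- If $k=0$, run $G$ for $P_+$, or the reverse of $G$ for $P_-$.
- Otherwise decrement $k$, call $P_-$, apply $R^{\pm1}$, call $P_+$, and increment $k$.

Call $P_+$ once from outside. Each procedure then has at most three call sites. Wire its $j$-th call site to entry $j$ of its push, and wire exit $j$ of its pop to the corresponding return site.

By induction on $k$, each call restores the counters and returns to the correct site. It applies $S^k(g)^{\pm1}$, because $S(h)^{\pm1}=hR^{\pm1}h^{-1}$. There are fewer than $2M$ calls, and $M$ of them run $G$ or its reverse. The stack value stays below $3^{\kappa+1}\le3M^2$. The total time is therefore $Mt+O(M^3)$.

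Apply this construction $\ell$ times, starting with $G_0$. We obtain a flowchart $G_\ell$ that applies $g_{\ell,i}$ in time $O_\ell(m^{\ell+B_0})$. It has $O(2^\ell)$ nodes and $3\ell$ additional counters. Running its reverse, then a transposition, then $G_\ell$ applies $\gamma_{\ell,i}$.

**Transferring the signs.** Let $F_0$ split on the sign of $\langle x,b_0\rangle$. On the negative wire it negates the $b_0$-coordinates of both $x$ and $y$. It then merges on the sign of $\langle y,b_0\rangle$.

Let $F_\ell$ be the following loop, with its own two counters:

> For $i=1,\dots,m$: apply $\gamma_{\ell,m+1-i}$ to $y$; run $F_{\ell-1}$; apply $\gamma_{\ell,i}$ to $x$.

Choose any $m^L$ signs. Let $x$ be the result of running $E_L$ on $b_L$ with those signs, and let $y=b_L$. Run $F_L$.

By induction along the run, $x$ retraces the execution of $E_L$ backwards. Indeed, Lemma 5 shows that each split in $F_0$ reads the sign used at the corresponding step, and $F_0$ undoes that step. Meanwhile $y$ undergoes $E_L$ forwards, with the signs being read. By Lemma 5, its $b_0$-coordinate is positive on entering $F_0$, so the merge accepts it.

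The run therefore reaches the exit, and its path determines all $m^L$ signs. The running times satisfy $T_\ell\le m(T_{\ell-1}+O_\ell(m^{\ell+B_0}))$, so $T_L=O_L(m^{L+B_0+1})$.

Different uses of the flowcharts $G_\ell$ can share their auxiliary counters. There are then $3L+3+2L$ counters in all. The dimension is
$$2(3L+1)+2(5L+3)+1=16L+9,$$
and the number of nodes is $O(2^L)$. ∎

## 4. Proof of Theorem 2

Fix the flowchart of Proposition 6. The inputs following a given path form an open cone. We may therefore take our inputs arbitrarily small and generic.

We will realize the flowchart by each kind of system, in every dimension $d\ge C_0L$, with $C_0$ absolute. The runs will give $2^{m^L}$ itineraries of length $O_L(m^{L+B})$, none a prefix of another. Each occurs on an open set, so it extends to any greater length. Taking the largest admissible power of two $m$ gives
$$\log p(n)\ge c\,n^{L/(L+B)}.$$
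The choice $L=\lfloor d/C_0\rfloor$ then proves Theorem 2. Surplus dimensions are filled with unused coordinates.

### 4.1. The piecewise isometry

Take one copy of $[-1,1]^d$ for each wire. Let $\Phi$ be the partial step map on their disjoint union, restricted to steps that stay in the cubes. On two copies of this union, define
$$T(\xi,+)=\begin{cases}(\Phi\xi,+)&\text{if defined,}\\(\xi,-)&\text{otherwise,}\end{cases}\qquad
T(\xi,-)=\begin{cases}(\Phi^{-1}\xi,-)&\text{if defined,}\\(\xi,+)&\text{otherwise.}\end{cases}$$
This is a bijection. Place the cubes in a row to form a box. Off finitely many hyperplanes, $T$ is an invertible piecewise isometry with rational data. For small inputs, its itinerary records the wires visited. This proves part 1.

### 4.2. The convex billiard

Systems of mirrors are known to simulate computation [18]. Here we must also make every mirror a facet of one convex polytope.

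**The skeleton.** Let $W$ be the vector space of the flowchart. Factor each gate into at most $16L+9$ rational reflections, each a separate node. Subdivide every wire by four new vertices, and put a vertex at each loose end. This gives a graph with $O(L2^L)$ vertices and maximum degree three.

Assign to the vertices $r$ algebraic unit vectors $e_r$, in a space $E$ of dimension $O(L)$, such that:

- distinct vertices at graph distance at most four have orthogonal vectors;
- $|\langle e_r,e_s\rangle|\le0.01$ for all $r\ne s$.

To do this, colour the graph with an absolutely bounded number of colours, so that vertices within distance four have different colours. Give each colour its own orthogonal copy of $\mathbb R^k$. In that copy, use random vectors with coordinates $\pm k^{-1/2}$. Hoeffding's inequality and a union bound show that $k=O(L)$ suffices.

We work in $E\oplus W$. Write $\sigma_u$ for reflection in $u^\perp$, and let $\sigma_0$ be the identity. For a path $r',r,r''$, put
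$$\nu(r',r,r'')=(e_{r'}+e_{r''}-2e_r)/\sqrt6.$$
Reflection in this unit normal sends $e_r-e_{r'}$ to $e_{r''}-e_r$. It fixes every vector orthogonal to both edges.

A line has *offset* $z$ along an edge if it is the line of that edge translated by a perpendicular vector $z$.

**Vertices of degree two.** At such a vertex impose
$$\langle\nu,x-e_r\rangle\ge|\langle\omega_r,x-e_r\rangle|,\qquad\nu=\nu(r',r,r'').\tag{4}$$
Here $\omega_r$ is either zero or a unit vector orthogonal to both edges. If it is zero, (4) is a single mirror.

Otherwise (4) consists of two perpendicular mirrors, with normals $\nu\pm\omega_r$, as in a roof prism. An incoming line with offset $z$ and $\langle z,\omega_r\rangle\ne0$ hits each mirror once, at distinct points within $O(|z|)$ of $e_r$. The product of the two reflections is $\sigma_\nu\sigma_{\omega_r}$.

In both cases the line leaves parallel to the next edge. If $z$ is orthogonal to both edges, the new offset is $\sigma_{\omega_r}z$.

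At a gate, let $\omega_r\in W$ be the unit normal of its reflection. Put $\omega_r=0$ at the other vertices of degree two, except for those specified next.

**Splits and merges.** Suppose a split $p$ tests the sign of $\langle w,\cdot\rangle$, where $w\in W$ is a unit vector. Label the first two vertices on its three legs $a,a'$ (incoming), $b,b'$ (negative), and $c,c'$ (positive). These six vertices and $p$ have orthonormal vectors.

With $\nu_-=\nu(a,p,b)$ and $\nu_+=\nu(a,p,c)$, impose
$$\langle\nu_-,x-e_p\rangle\ge0,\qquad\langle\nu_+,x-e_p\rangle\ge0.\tag{5}$$
Put
$$f=e_b+\tfrac23e_{b'},\qquad f'=\sigma_{\nu_-}f=-\tfrac13e_a+\tfrac23(e_p+e_b+e_{b'}),\qquad\lambda=|f|>1,$$
and set
$$\omega_a=\omega_c=\frac{w-f/\lambda}{\sqrt2},\qquad\omega_b=\frac{w-f'/\lambda}{\sqrt2}.$$
These choices are allowed: $f$ is orthogonal to the edges at $a$ and $c$, and $f'$ is orthogonal to the edges at $b$.

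Suppose a line reaches $a$ with offset $uw+z\in W$, where $z\perp w$ and $u\ne0$. It leaves as the line
$$e_p+uf/\lambda+z+t(e_p-e_a).$$
On this line the two expressions in (5) equal $(u/\lambda-3t)/\sqrt6$ and $-3t/\sqrt6$.

- If $u<0$, the line meets the $\nu_-$ mirror first. It leaves towards $b$ with offset $uf'/\lambda+z$.
- If $u>0$, it meets the $\nu_+$ mirror first. It leaves towards $c$ with offset $uf/\lambda+z$.

In either case, the next vertex restores the offset $uw+z$. This realizes the split. A merge is the same construction traversed backwards.

**Convexity.** Let $\Pi$ be defined by all inequalities (4) and (5), together with a large rational cube. Its data are algebraic.

We claim that each inequality attached to $r$ is strict at $e_s$ for all $s\ne r$. For every normal $\nu$ at $r$,
$$\langle\nu,e_s-e_r\rangle\ge(2-0.04)/\sqrt6>0.8.$$
On the other hand, $|\langle\omega_r,e_s-e_r\rangle|\le1/\sqrt2$. This is trivial when $\omega_r\in W$. For $r=a,c$, it follows from $\langle f,e_r\rangle=0$ and $|\langle f,e_s\rangle|\le1$. For $r=b$, it follows because all the numbers $\langle f',e_s\rangle$ lie in $[-\frac13,\frac23]$. This proves the claim. In particular, midpoints of edges are interior points of $\Pi$.

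Start along the entry edge, with a small generic input as offset, and follow the local rules above. Every bounce occurs near some $e_r$. It satisfies the inequalities attached to $r$, with exactly one equality. By the claim, it satisfies all other inequalities strictly. It therefore lies in the relative interior of a facet of $\Pi$.

By convexity, the segments between bounces lie in $\Pi$. We have obtained a nonsingular billiard orbit following the run, with at most two bounces per vertex. Two different runs first separate at a split. There they hit different facets after the same number of bounces. This proves part 2. ∎

## 5. Proof of Theorem 3

Fix a triangulation of the surface by Euclidean triangles, and regard all its vertices as cone points. This can only increase the count, since a saddle connection is determined by its first piece. Rescale so that the unit neighbourhoods of the cone points are disjoint standard cones.

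Let $N(L)$ count oriented saddle connections of length at most $L$. Each crosses $O(L)$ edges of the triangulation.

The following form of a lemma of Goemans (see [17]) replaces the Diophantine estimate in [19].

**Lemma 7.** Let $u_1,\dots,u_D$ be arbitrary real numbers, and let $H\ge1$. The positive numbers $\sum k_iu_i$, with integers $|k_i|\le H$, meet only $O(D\log(2DH))$ intervals $[2^j,2^{j+1})$.

*Proof.* Choose a number from every other occupied interval. We obtain $k$ numbers, each less than half the previous one. Their subset sums are distinct, so $2^k\le(2kH+1)^D$. ∎

An *empty triangle* is a continuous map from a nondegenerate Euclidean triangle to the surface that sends the vertices to cone points and maps the rest locally isometrically into the regular part.

**Lemma 8.** For $L\ge2$, any given saddle connection is the base of at most $L^C$ empty triangles with sides at most $L$.

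*Proof.* Fix a side of the saddle connection. Draw the base as $P=(0,0)$, $Q=(s,0)$, where $2\le s\le L$, and draw the apex as $A=(x,y)$ with $y>0$. Any two of the triangle maps agree on their common domain, by continuation from the base. In particular, the apex determines the triangle.

Unfold the triangulation around $P$ from $PQ$ to $PA$, and then along $PA$. This expresses $A$ as a sum of $O(L)$ unfolded edges. Their directions are $\theta_0+\sum k_j\alpha_j$, with integers $k_j=O(L)$. Here $\theta_0$ depends only on the base and side, and the $\alpha_j$ are $\pi$ and the angles of the triangulation.

So $y$ is an integer combination of $L^C$ fixed real numbers, with coefficients $O(L)$. By Lemma 7, it suffices to count the apexes with $h\le y<2h$, for one fixed $h$.

Use the coordinates $u=hx/y$ and $v=h(s-x)/y$, which are $h$ times the cotangents of the base angles. They satisfy $|u|,|v|\le L$ and $u+v\ge1$. On this convex region, the map
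$$A=\Psi(u,v)=\frac{s}{u+v}(u,h)$$
is $CL^2$-Lipschitz.

Suppose two distinct apexes $A_1,A_2$ have coordinates within $\delta L^{-2}$ of each other, for a small constant $\delta$. Their triangles intersect in the triangle with apex
$$Z=\Psi(\max(u_1,u_2),\max(v_1,v_2)),$$
and $|Z-A_i|<1$ for $i=1,2$. Neither apex lies in the other triangle, since both triangles are empty. Hence $Z$ is a transverse crossing of two sides.

From the image of $Z$, two geodesics in different directions then reach cone points within distance less than $1$. This is impossible in disjoint standard cones. The points $(u,v)$ are therefore $\delta L^{-2}$-separated, so there are $O(L^6)$ of them. ∎

Now we use Scheglov's connecting diagonal. Let $c\le L$, with $c$ larger than a fixed constant. The directions of saddle connections of length at most $L$ divide the circles of directions at the cone points into $N(L)$ arcs. At most $2N(L-c)$ arcs have an endpoint whose connection has length at most $L-c$. At most $CL$ arcs have angle greater than $1/L$.

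For each remaining arc, the open sector of radius $L$ contains no cone point. Its two bounding connections therefore span an empty triangle with sides at most $L$. Their lengths differ by less than $c$, and their angle is at most $1/L$. So the third side is a saddle connection of length at most $c+1$.

The triangle determines the arc. Lemma 8 now gives
$$N(L)\le2N(L-c)+L^CN(c+1).\tag{6}$$

Take $k=\lfloor\log_2L\rfloor$ and $c=L/k$. Apply (6) at the lengths $2c,3c,\dots,kc$. Since $2^k\le L$, for large $L$ we obtain
$$N(L)\le L^C\,N\big(2L/\lfloor\log_2L\rfloor\big).$$
It takes $O(\log L/\log\log L)$ iterations to pass from $L$ to below $\sqrt L$. Hence
$$\log N(L)\le\log N(\sqrt L)+O(\log^2L/\log\log L).$$
Summing over repeated square roots proves the bound for surfaces.

For a polygon, apply this to its double, with the vertices marked. Generalized diagonals lift to saddle connections. A diagonal with $n$ reflections has length $O(n)$, so the bound also holds for combinatorial length. ∎
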